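\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\adv}{\textup{adv}}
\newcommand{\rec}{\textup{rec}}
\newcommand{\err}{\textup{err}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
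\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{The Joanny--de Gennes law for Poisson defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a liquid on a flat wall which carries a Poisson cloud of chemical defects of small intensity $\rho$. We prove that the advancing contact angle almost surely satisfies
\[\cos\theta_Y-\cos\theta_{\adv}=\Big(\frac{F_{\adv}^2}{2\pi\sin^2\theta_Y}+o(1)\Big)\rho\log\frac1\rho ,\]
where $\theta_Y$ is the Young angle of the clean wall and $F_{\adv}$ is the largest force that one defect can exert. The receding angle obeys the symmetric formula. This is the law predicted by Joanny and de Gennes in 1984, with its cutoff length identified. The result holds for the full capillary problem, in all directions, for every Young angle and for defects of any shape, sign and strength. The interface is not assumed to be a graph. We prove the same law for the planar Bernoulli free boundary problem. This settles, in the physical dimension, the question of Feldman and Kim on Poisson media.
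\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A drop on a real surface can rest with any apparent contact angle in an interval $[\theta_{\rec},\theta_{\adv}]$. The standard explanation of this \emph{contact angle hysteresis} is due to Joanny and de Gennes \cite{JdG}. In their model the surface carries sparse, randomly placed defects. The contact line is caught by a defect, stretches like a spring, and snaps off. They predicted that the hysteresis equals the number of defects per unit area times the energy lost in one such event. Their argument linearizes the interface, treats the defects as independent, and involves a large-scale cutoff in the spring constant. It remains the reference point for experiments, see for example \cite{RQ,LD}. In this paper we prove the prediction.

We work with two models. Let $\HH=\R^2\times[0,\infty)$, with points $(X,z)$ and wall $\{z=0\}$. In the \emph{capillary problem}, with unit surface tension and no gravity, the liquid occupies a set $E\subset\HH$ and
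\begin{equation}\label{e.cap}
\begin{cases}
\partial E \hbox{ has zero mean curvature} & \hbox{in } \{z>0\},\\
E \hbox{ meets the wall at the angle } \theta(X) & \hbox{along the contact line.}
\end{cases}
\end{equation}
Its small angle limit is the \emph{Bernoulli problem} for the height $u:\R^2\to[0,\infty)$,
\begin{equation}\label{e.ber}
\begin{cases}
\Delta u=0 & \hbox{in } \{u>0\},\\
|\grad u|=Q(X) & \hbox{on } \partial\{u>0\}.
\end{cases}
\end{equation}

Our starting point is the work of Feldman and Kim \cite{FK}. They computed the hysteresis of \eqref{e.ber} for small defects on a lattice, when the contact line has a rational direction. In that situation the line rests on a row of defects, all of which are fully loaded at once. They left open both Poisson media and the capillary problem \cite[Section 1.3]{FK}. In a random medium the loads are not synchronized. The line selects its own position in a medium with arbitrarily large voids and clusters, and the answer has a different form: it is quadratic in the strength of a defect, and it contains a logarithm.

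\subsection{Statement of main results and ideas}

As in \cite[Definition 7.1]{FK}, pinning is defined through viscosity barriers. For \eqref{e.cap}, a \emph{barrier} is a closed set $A\subset\HH$ which the liquid cannot enter. When $\partial A$ is smooth this means that $\HH\setminus A$ is mean convex and meets the wall at an angle at most $\theta(X)$. The general definition is in Section \ref{s.setting}. It imposes no regularity and no topology. The vapor region of any classical solution of \eqref{e.cap} is a barrier.

Throughout, $e\in S^1$ is the inner normal of the wetted region. Receding quantities for \eqref{e.cap} are obtained from advancing ones by exchanging liquid and vapor, which replaces $(\theta,e)$ by $(\pi-\theta,-e)$.

\subsubsection{The single-site problem}
A defect is a continuous function $\theta_1:\R^2\to(0,\pi)$ equal to a constant $\theta_Y$ outside $B_1$. Use orthonormal coordinates $X=(x,y)$ with $y=-X\cdot e$. Let $k_*(e)\geq0$ be the supremum of those $k\geq0$ for which \eqref{e.cap}, with $\theta=\theta_1$, has a barrier lying between two sets of the form
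\[\{y\geq -z\cot\theta_Y+k\log(1+|x|+z)\pm C\}.\]
A logarithmic tail with coefficient $k$ carries the force $\pi k\sin^2\theta_Y$ along the wall. We therefore call
\[F_{\adv}(e):=\pi k_*(e)\sin^2\theta_Y\]
the \emph{advancing force} of the defect, and define $F_{\rec}(e)\geq0$ by exchanging the phases.

For \eqref{e.ber} a defect is a positive continuous function $1+q$ with $q=0$ outside $B_1$. The corresponding quantities are the extremal capacities $k_{\rec}(e)\leq0\leq k_{\adv}(e)$ of \cite{FK}. They are the infimum and supremum of the $k$ for which there is a single-site solution, asymptotic to a half-plane solution, with $u=X\cdot e+k\log|X|+O(1)$ at infinity in $\{u>0\}$.

\begin{theorem}[Proposition \ref{p.single} and Section \ref{s.outline}]\label{t.single}
The quantities $F_{\adv}$, $F_{\rec}$, $k_{\adv}$, $k_{\rec}$ are finite and continuous on $S^1$. If $\theta_1\geq\theta_Y$ and $\theta_1\not\equiv\theta_Y$, then $F_{\adv}>0$ on $S^1$. If $q\geq0$ and $q\not\equiv0$, then $k_{\adv}>0$ on $S^1$. For defects of the opposite sign, $F_{\rec}>0$ and $k_{\rec}<0$.
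\end{theorem}

\subsubsection{Poisson media}
Let $\cZ$ be a Poisson point process in $\R^2$ of intensity $\rho$. Fix a compact subinterval of $(0,\pi)$ containing the range of $\theta_1$. A \emph{medium built on $\cZ$} is a continuous function $\theta$ with values in this interval such that
\begin{itemize}
\item $\theta=\theta_Y$ outside the discs $B_1(Z)$, $Z\in\cZ$;
\item $\theta=\theta_1(\cdot-Z)$ on $B_1(Z)$ whenever this disc meets none of the others.
\end{itemize}
Thus any bounded rule for overlapping defects is allowed. The advancing angle is
\[\theta_{\adv}(e):=\sup\big\{\vartheta:\hbox{ some nonempty barrier avoids the wedge }\{X\cdot e>z\cot\vartheta\}\big\}.\]
The receding angle $\theta_{\rec}(e)$ is $\pi$ minus the advancing angle of $\pi-\theta$ in the direction $-e$.

\begin{theorem}[Propositions \ref{p.lower} and \ref{p.upper}]\label{t.cap}
For every $\ep>0$ there is $\rho_0>0$ with the following property. If $\rho<\rho_0$ then almost surely, for every medium built on $\cZ$ and every $e\in S^1$,
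\[\left|\frac{\cos\theta_Y-\cos\theta_{\adv}(e)}{\rho\log(1/\rho)}-\frac{F_{\adv}(e)^2}{2\pi\sin^2\theta_Y}\right|\leq\ep,\qquad
\left|\frac{\cos\theta_{\rec}(e)-\cos\theta_Y}{\rho\log(1/\rho)}-\frac{F_{\rec}(e)^2}{2\pi\sin^2\theta_Y}\right|\leq\ep .\]
\end{theorem}

In the language of \cite{JdG}, each side of the hysteresis is $\rho F^2/(2K)$, where $K=\pi\sin^2\theta_Y/\log\ell$ is the stiffness of the contact line and $\ell$ is a cutoff. The theorem shows that $\ell=\rho^{-1+o(1)}$. This is the spacing of the defects \emph{along the line}. The nearest neighbor distance $\rho^{-1/2}$ would give half of the correct constant.

Media $Q$ for \eqref{e.ber} are built on $\cZ$ in the same way, with values in a fixed compact subinterval of $(0,\infty)$. Let $Q_{\adv}(e)$ be the supremum of the $\alpha$ for which there is a supersolution $u\geq\alpha(X\cdot e)_+$. Let $Q_{\rec}(e)$ be the infimum of the $\alpha$ for which there is a nontrivial subsolution $u\leq\alpha(X\cdot e)_+$.

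\begin{theorem}[Propositions \ref{p.lower} and \ref{p.upper}]\label{t.ber}
In the same almost sure and uniform sense, as $\rho\to0$,
\[Q_{\adv}(e)=1+\Big(\frac\pi2k_{\adv}(e)^2+o(1)\Big)\rho\log\frac1\rho,\qquad
Q_{\rec}(e)=1-\Big(\frac\pi2k_{\rec}(e)^2+o(1)\Big)\rho\log\frac1\rho .\]
\end{theorem}

In the normalization of \cite{FK}, with unit intensity and defects of radius $\delta$, we have $\rho=\delta^2$ and the correction is $\pi k^2\delta^2\log(1/\delta)$. So the order $\delta^2$ expected in \cite{FK} is correct up to a logarithm, and the logarithm is present.

Both halves of the proof give more than the definitions require. Beyond the threshold there is no barrier even if it may cross the limiting plane by a sublinear amount. Hence the bounds apply to the apparent angle of every equilibrium which is sublinearly close to a wedge, whether it is stable or not. Below the threshold we construct barriers which stay within $C(1+|X|+z)^{2/3}$ of the plane.

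Here is the computation behind the constant, for \eqref{e.ber}. Put $\lambda=\log(1/\rho)$. A defect which holds the line back by a distance $t$ creates a tail $k\log|X|$ with $k\approx t/\lambda$, and so exerts the force $\pi t/\lambda$. It lets go when $k=k_{\adv}$. If the distances $t$ are equidistributed, the force per unit length is
\[\rho\int_0^{k_{\adv}\lambda}\frac{\pi t}{\lambda}\,dt=\frac\pi2k_{\adv}^2\,\rho\lambda .\]
We justify this in a window of width $1/\rho$ and height $\lambda$. Such a window holds only about $\lambda$ defects, so the law of large numbers fails in it with probability $\rho^{c}$, where $c$ is small. The effect we are measuring is far smaller than $\rho^c$, and an extremal contact line seeks out the exceptional windows.

The main step is to show that they do not matter (Theorem \ref{t.renorm}). We do not attempt to describe the interface. We follow a single point at which it is supported by a plane, and move that point from a macroscopic scale down to the scale $1/\rho$. At each step a removable singularity estimate (Proposition \ref{p.descent}) moves the point off the bad regions at a summable cost in the slope. The point ends in a typical window, where the computation above applies. This argument is used on an arbitrary barrier for the upper bound, and on a Perron envelope for the lower bound.

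A second difficulty is specific to \eqref{e.cap}. A barrier may be a thin sheet with many holes, and then it cannot be patched to anything. We thicken it by solving an obstacle problem for the perimeter (Lemma \ref{l.fill}). This is why the two bounds involve the same constant.

\subsection{Comparison with previous literature}

\subsubsection*{Hysteresis in periodic media}
The pinning interval was studied for capillary drops by Caffarelli and Mellet \cite{CM}, and for the Bernoulli model by Kim \cite{Kim} and Feldman \cite{Fel}. See \cite{LFO} for recent computations. The closest result to ours is \cite[Theorem 1.4]{FK}, which in the plane reads $Q_{\adv}(\xi/|\xi|)=1+\pi\delta|\xi|^{-1}k_{\adv}+o(\delta)$ for irreducible $\xi\in\Z^2$. From \cite{FK} we take the extremal capacities, the pulling experiment that characterizes them, and the idea of patching single-site profiles to an outer solution. Our logarithmic barriers are a variant of those in \cite[Lemma 3.4]{FKext}. The finiteness of $k_{\adv}$ is proved in \cite{FKext} for small defects and is left open in general in \cite{FK}. Results of \cite{FK,FKext} enter our proofs only in Lemma \ref{l.onesided}, and only for \eqref{e.ber}.

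\subsubsection*{Pinning in random media}
A positive pinning threshold among Poisson obstacles was obtained by Dirr, Dondl and Scheutzow \cite{DDS} for the Laplacian, and by Dondl, Scheutzow and Throm \cite{DST} for fractional Laplacians, which include the linearized contact line. For curvature driven lines, Courte, Dondl and Ortiz \cite{CDO} proved that the threshold is of order $\sqrt\rho$, and Fischer and Ingmanns \cite{FI} proved homogenization above a multiple of that scale. These results do not identify the leading constant. Renormalization with sparse bad boxes is a standard tool in percolation, and was applied to depinning by Bodineau and Teixeira \cite{BT}. We combine it with the perturbed test function method of Evans \cite{Evans}.

\subsubsection*{Viscosity methods for minimal surfaces}
Treating a minimal surface through the test surfaces that touch it follows Caffarelli and C\'ordoba \cite{CC} and Savin \cite{Savin}. Viscosity forms of Young's law appear in \cite{DFM,CF}.

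\subsection{Open questions}

\subsubsection*{The next order}
Our proof gives no rate. We expect a relative error of order $\log\lambda/\lambda$, because the active defects are about $1/(\rho\lambda)$ apart.

\subsubsection*{Smooth equilibria}
For angles inside the interval we construct an advancing and a receding barrier. We do not study the regularity of the capillary surfaces trapped between them.

\subsubsection*{Higher dimensions}
We treat two dimensional walls only. In higher dimensions there should be no logarithm, and the constant should be an integral of the height dependent capacities of \cite{FK}.

\section{Setting and viscosity solution theory}\label{s.setting}

We write points of $\HH$ as $(X,z)=(x,y,z)$, and put $\xi=(x,z)\in\Pi:=\R\times[0,\infty)$. The part of a set \emph{over} $\Omega\subset\Pi$ is the part where $\xi\in\Omega$. Interiors and boundaries are relative to $\HH$ or $\Pi$. We write $\Box_r(x_0)=[x_0-r,x_0+r]\times[0,r]$ and $\Box_r=\Box_r(0)$.

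\subsection{Barriers}
We use the solution notions of \cite[Section 2]{FK} for \eqref{e.ber}. A continuous $u\geq0$ is a supersolution if, whenever a smooth $w$ touches it from below at $X$, either $\Delta w(X)\leq0$, or $w(X)=0$ and $|\grad w(X)|\leq Q(X)$. It is a subsolution if, whenever $w$ touches it from above in $\overline{\{u>0\}}$ at $X$, either $\Delta w(X)\geq0$, or $w(X)=0$ and $|\grad w(X)|\geq Q(X)$.

We handle three cases at once. Each has a parameter $\tau$, a coefficient $a(X)$, and a class of barriers.

\begin{definition}
Let $U\subset\HH$ be open. A relatively closed set $A\subset U$ is a \emph{barrier} in $U$ if the following holds.
\begin{itemize}
\item[(C)] \emph{Capillary case}: $\tau=1$, $a=-\cot\theta$. Let $\phi$ be smooth with $\grad\phi\neq0$, and let $\phi|_A$ have a local minimum at $(X,z)$. Then at that point either $\dv(\grad\phi/|\grad\phi|)\geq0$, or $z=0$ and $\partial_z\phi\geq|\grad\phi|\cos\theta(X)$.
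\item[(A)] \emph{Advancing Bernoulli case}: $\tau=0$, $a=-1/Q$. Near each point of $U$, $A$ coincides with $\{z\geq u(X)\}$ for a local supersolution $u$.
\item[(R)] \emph{Receding Bernoulli case}: $\tau=0$, $a=1/Q$. Near each point of $U$, $A$ coincides with $\{X\in\overline{\{u>0\}},\ z\leq u(X)\}$ for a local subsolution $u$.
\end{itemize}
\end{definition}

Following vertical lines, one sees that a barrier of type (A) which meets every vertical line comes from a single supersolution. Likewise a barrier of type (R) with bounded vertical sections comes from a single subsolution. Barriers of type (C) are closed under local Hausdorff limits, by the usual argument with a strict minimum.

We take $y=-X\cdot e$ in cases (C) and (A), and $y=X\cdot e$ in case (R). In all cases the question is then for which $t$ the set $\{y\geq tz\}$ contains a nonempty barrier.

Let $a_0$ be the background value of $a$, let $a_1$ be the single-site profile, and let $[a_-,a_+]$ contain the range of $a$. Put $m=\sqrt{\tau+a_0^2}$. Thus $m=1/\sin\theta_Y$ in case (C) and $m=1$ otherwise. For a graph $y=\varphi(\xi)$ define
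\[\cL\varphi=\mathbf A(\grad\varphi):D^2\varphi=(\tau+\varphi_z^2)\varphi_{xx}-2\varphi_x\varphi_z\varphi_{xz}+(1+\varphi_x^2)\varphi_{zz},\qquad \fa(P)=\frac{P_2}{\sqrt{1+P_1^2}} .\]
The equilibrium equations are $\cL\varphi=0$ in $\Pi$ and $\fa(\grad\varphi)=a(x,\varphi)$ on the wall. Fix $\delta_0\in(0,1)$ with $\tau+t^2>0$ for $t\in[a_--\delta_0,a_++\delta_0]$. Then fix $p_1\in(0,\frac12]$ so small that
\begin{equation}\label{e.K}
|\fa(P)-P_2|\leq\delta_0/8\quad\hbox{on}\quad\cK:=(-p_1,p_1)\times(a_--\delta_0,a_++\delta_0).
\end{equation}
The matrices $\mathbf A(P)$, $P\in\cK$, are uniformly elliptic.

\begin{definition}
A lower semicontinuous $\psi:\Omega\to\R\cup\{+\infty\}$, with $\Omega\subset\Pi$ open, is a \emph{graph supersolution} if the following holds. Whenever a smooth $\varphi$ touches $\psi$ from below at $\xi=(x,z)$, with $\grad\varphi(\xi)\in\cK$ and $\cL\varphi(\xi)>0$, we have $z=0$ and $\fa(\grad\varphi(\xi))\leq a(x,\psi(\xi))$.
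\end{definition}

\begin{lemma}\label{l.basic}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Being a barrier is a local property, preserved by finite unions. The set $U$ is a barrier in $U$ for every coefficient.
\item Let $\varphi$ be smooth with $\grad\varphi\in\cK$ and $\cL\varphi\leq0$. Then $\{y\geq\varphi\}$ is a barrier away from its contact line. It is a barrier if also $\fa(\grad\varphi)\leq a(x,\varphi)$ on the wall.
\item If $A$ is a barrier over $\Omega$, locally bounded below in $y$, then $\psi_A(x,z):=\inf\{y:(x,y,z)\in A\}$ is a graph supersolution.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. In case (C), $\phi=y-\varphi$ satisfies $\dv(\grad\phi/|\grad\phi|)=-|\grad\phi|^{-3}\cL\varphi$, and the angle condition for $\phi$ is $\fa(\grad\varphi)\leq a$. This gives (iii), and (ii) off the contact line. On the contact line the gradient of a test function is a nonnegative combination of $\grad\phi$ and $(0,0,1)$, so it satisfies the angle condition if $\grad\phi$ does.

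In cases (A) and (R) we have $\varphi_z<0$ and $\varphi_z>0$ respectively, so the graph can be written locally as $z=w(X)$. Differentiating $w(x,\varphi(x,z))=z$ gives $\cL\varphi=-\varphi_z^3\Delta w$ and $|\fa(\grad\varphi)|=1/|\grad w|$. Now (ii) and (iii) follow from the definitions.
\end{proof}

We will often use (i) as follows. A finite union of closed sets is a barrier provided that every point at which one of the sets fails to be a barrier is interior to the union.

\subsection{Supports}

\begin{definition}
A graph supersolution $\psi$ has a \emph{$(P,r,\beta)$-support} at $X_0=(x_0,y_0)$ if its domain contains $\Box_r(x_0)$ and, with $\xi_0=(x_0,0)$,
\[\psi(\xi_0)=y_0,\qquad\psi(\xi)\geq y_0+P\cdot(\xi-\xi_0)-\beta r\quad\hbox{on }\Box_r(x_0).\]
\end{definition}

Since $z\geq0$, a support remains a support when $P_2$ is lowered. To localize touching points we use
\[g(\xi)=-16x^2-\Lambda z(2-z),\]
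with $\Lambda\geq17$ so large that $\mathbf A(P):D^2g\geq1$ for $P\in\cK$. Note that $\Delta g>0$, that $g\leq0$ on $\Box_1$, and that $g\leq-4$ on $\Box_1\setminus\Box_{1/2}$.

\begin{lemma}\label{l.touch}
Let $\psi$ have a $(P,r,\beta)$-support at $X_0$, and let $w$ be continuous on $\Box_r(x_0)$ with $\osc w\leq\beta r$. Put
\begin{equation}\label{e.test}
\varphi(\xi)=y_0+P\cdot(\xi-\xi_0)+\beta r\,g((\xi-\xi_0)/r)+w(\xi).
\end{equation}
Then the minimum of $\psi-\varphi$ over $\Box_r(x_0)$ is attained at a point $\xi_1\in\Box_{r/2}(x_0)$, and $|\psi(\xi_1)-y_0-P\cdot(\xi_1-\xi_0)|\leq\beta r$.
\end{lemma}

\begin{proof}
We may assume $w(\xi_0)=0$. Then $\psi-\varphi$ vanishes at $\xi_0$ and is at least $2\beta r$ outside $\Box_{r/2}(x_0)$. The last claim follows from the support and from $\psi(\xi_1)\leq\varphi(\xi_1)$.
\end{proof}

\subsection{Logarithmic barriers}
Given a center $X_0$ and a \emph{tilt} $p$ with $|p|\leq p_1/4$, define the \emph{flat coordinates}
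\[\zeta=\Big(x-x_0+\frac{a_0pz}{\sqrt{1+p^2}},\ \frac{mz}{\sqrt{1+p^2}}\Big)\in\Pi,\qquad v=y-y_0-p(x-x_0)-a_0\sqrt{1+p^2}\,z .\]
The planes $\{v=\textup{const}\}$ are equilibria of the clean wall. We write $v_A(\zeta)$ for $\psi_A$ in these coordinates. For a graph $v=\varphi(\zeta)$ with small gradient, a Taylor expansion gives
\begin{equation}\label{e.lin}
\cL=m^2\Delta\varphi+O(|\grad\varphi||D^2\varphi|),\qquad\fa=a_0+\frac{m}{1+p^2}\,\partial_2\varphi+O(|\grad\varphi|^2).
\end{equation}
The plane through $(X_0,0)$ with gradient $P=(p,P_2)$ is exactly
\begin{equation}\label{e.plane}
v=m^{-1}(1+p^2)(\fa(P)-a_0)\,\zeta_2 .
\end{equation}

Let $\sigma\geq1$ and fix a sign $\pm$. For $k\in\R$ and $c=(c_1,c_2)$ with $|c_2|\geq\sigma$ and $\pm kc_2\leq0$, define
\[G^\pm_{k,c}(\zeta)=k\log\varrho\pm\frac{|k|\sigma}{2\varrho},\qquad\varrho=\max\{|\zeta-c|,\sigma\}.\]
If $c_2<0$ this function is smooth on $\Pi$. If $c_2>0$ we call the disc $\{|\zeta-c|\leq\sigma\}$ its \emph{core}. The next lemma says that these functions can be added, although the equations are nonlinear.

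\begin{lemma}\label{l.super}
For each $c_0>0$ there is $\ep_0>0$ with the following property. Let $\varphi=\chi+\sum_iG^\pm_{k_i,c_i}$, where $\sum|k_i|\leq\ep_0\sigma$ and
\[|\grad\chi|\leq b\leq\ep_0,\qquad\pm\Delta\chi\geq\max\{c_0|D^2\chi|,b^3\},\qquad\pm\partial_2\chi\geq b^{3/2}\hbox{ on the wall}.\]
Then outside the cores $|\grad\varphi|\leq3\ep_0$, and the graph $v=\varphi$ satisfies
\[\pm\cL\geq c\Big(|\Delta\chi|+\sum|k_i|\sigma\varrho_i^{-3}\Big),\qquad\pm(\fa-a_0)\geq c\Big(b^{3/2}+\sum|k_i|\sigma\varrho_i^{-2}\Big)\hbox{ on the wall},\]
with $c=c(m)>0$. The case of constant $\chi$ and $b=0$ is allowed.
\end{lemma}

\begin{proof}
The radial derivative of $G^\pm_{k,c}$ is $k/\varrho$ times a number in $[\frac12,\frac32]$, and $\Delta\varrho^{-1}=\varrho^{-3}$. Hence $|\grad\varphi|\leq b+2\sum|k_i|\varrho_i^{-1}\leq3\ep_0$, and
\[\pm\Delta\varphi=|\Delta\chi|+\tfrac12\sum|k_i|\sigma\varrho_i^{-3},\qquad\pm\partial_2\varphi\geq b^{3/2}+\tfrac12\sum|k_i|\sigma\varrho_i^{-2}\hbox{ on the wall}.\]
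H\"older's inequality with weights $|k_i|$ gives
\begin{align*}
|\grad\varphi|^2&\leq2b^2+8\ep_0\sum|k_i|\sigma\varrho_i^{-2},\\
|\grad\varphi||D^2\varphi|&\leq3\ep_0|D^2\chi|+Cb\sum|k_i|\varrho_i^{-2}+C\ep_0\sum|k_i|\sigma\varrho_i^{-3}.
\end{align*}
Split the middle sum according to whether $b\varrho_i\leq\ep_0^{1/3}\sigma$. This bounds the middle term by $C\ep_0^{1/3}(\sum|k_i|\sigma\varrho_i^{-3}+b^3)$. So the errors in \eqref{e.lin} are absorbed when $\ep_0$ is small.
\end{proof}

We always take $\ep_0$ so small that, in the original coordinates, these graphs have gradient in $\cK$ with first component in $[-p_1/2,p_1/2]$.

\section{A removable singularity estimate for supports}\label{s.removable}

This section is deterministic. We use only that $a\leq a_+$, and that $a=a_0$ outside the unit discs around the defect centers.

\subsection{Moving a support off a small set}
The next proposition replaces a support at scale $r$ by a support at a much smaller scale. The new support either avoids a few prescribed short intervals, or is steeper by a prescribed amount $M$. It is essential that $M$ may be of order one, while the loss $\beta$ is a power of the ratio of the scales and the tilt hardly changes.

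\begin{proposition}\label{p.descent}
For every sufficiently small $\omega>0$ there are $\gamma\in(0,1)$, $C$, and $C_n$ for $n\geq1$, with the following property. Let $\psi$ have a $(P,r,\beta)$-support at $X_0$, let $\Sigma\subset\R$ have at most $n$ points, and let $M,\sigma>0$. Suppose that
\[|P_1|\leq\frac{p_1}2,\qquad a_--\frac{\delta_0}2\leq P_2\leq a_++\frac{\delta_0}2-M,\qquad C_nM\Big(\frac\sigma r\Big)^\gamma\leq\beta\leq\frac M{C_n}.\]
Then there are $X_1=(x_1,y_1)\in B_{3r/4}(X_0)$ and $P'\in\cK$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|y_1-y_0-P_1(x_1-x_0)|\leq\beta r$;
\item $|P'-P|\leq2M$ and $|P_1'-P_1|\leq\omega(P_2'-P_2)+C\beta$;
\item $\fa(P)+\frac12(P_2'-P_2)_+-C\beta\leq\fa(P')\leq a(X_1)$;
\item $\psi$ has a $(P',s,C_nMs/\sigma)$-support at $X_1$ for every $s\leq\sigma$;
\item if $\dist(x_1,\Sigma)\leq\sigma$, then $P_2'\geq P_2+M$.
\end{enumerate}
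At \emph{full amplitude}, meaning $M=a_++\delta_0/2-P_2$, we have $\dist(x_1,\Sigma)>\sigma$.
\end{proposition}

\begin{proof}
{\bf Step 1.} (A homogeneous subsolution) Let
\[\Phi(\xi)=z|\xi|^{-\gamma}+\sqrt\gamma\,|\xi|^{1-\gamma}.\]
The Hessian of the first term is $O(\gamma|\xi|^{-1-\gamma})$. The Hessian of $|\xi|^{1-\gamma}$ has eigenvalues $(1-\gamma)|\xi|^{-1-\gamma}$ and $-\gamma(1-\gamma)|\xi|^{-1-\gamma}$. So for small $\gamma$,
\[\mathbf A(P):D^2\Phi>0\ \hbox{ for }P\in\cK,\qquad\big||\xi|^\gamma\grad\Phi-(0,1)\big|\leq\frac\omega8,\qquad2^{-\gamma/2}\geq1-\frac\omega8 .\]

{\bf Step 2.} (Separating the points) Choose $D$ with $n(2/D)^\gamma\leq\omega$. Start with $\Sigma'=\Sigma\cap[x_0-r,x_0+r]$ and $\sigma'=2\sigma$. While two points of $\Sigma'$ are within $D\sigma'$ of each other, delete one of them and multiply $\sigma'$ by $2D+1$. At the end $\Sigma'$ is $D\sigma'$-separated, every initial point is within $\sigma'/2$ of $\Sigma'$, and $\sigma'\leq2(2D+1)^n\sigma$. If $C_n$ is large, the hypothesis forces $\sigma'\leq r/2$. Define
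\[w(\xi)=(1+\omega)M(\sigma')^\gamma\sum_{x_*\in\Sigma'}\Phi(x-x_*,z+\sigma').\]
At any $\xi\in\Pi$ all the distances $|(x-x_*,z+\sigma')|$ are at least $\sigma'$, and at most one is less than $D\sigma'/2$. Therefore
\[|w_x|\leq\omega w_z,\qquad0\leq w_z\leq(1+3\omega)M,\qquad|D^2w|\leq CnM/\sigma .\]
If $z=0$, $|x-x_0|\leq r/2$ and $\dist(x,\Sigma)\leq\sigma$, then one of the distances is at most $\sqrt2\sigma'$, and so $w_z\geq(1+\omega/2)M$. Finally, for large $C_n$, on $\Box_r(x_0)$ we have $\osc w\leq C_nM\sigma^\gamma r^{1-\gamma}\leq\beta r$.

{\bf Step 3.} (Touching) Let $\varphi$ be as in \eqref{e.test}. Then $\grad\varphi=P+\grad w+O(\beta)$, and the last term is at most $\omega M/2$ if $C_n$ is large. Since $M\leq a_+-a_-+\delta_0$, we get $\grad\varphi\in\cK$ for small $\omega$. By Step 1 and the choice of $g$, $\cL\varphi>0$. So the point $\xi_1$ of Lemma \ref{l.touch} lies on the wall. Put $y_1=\psi(\xi_1)$ and $P'=\grad\varphi(\xi_1)$. Then $\fa(P')\leq a(X_1)$.

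The location of $X_1$ and (a) come from Lemma \ref{l.touch}. Parts (b) and (e) come from Step 2, and (d) from Taylor's formula. On $\cK$ we have $\partial_2\fa\geq\frac34$ and $|\partial_1\fa|\leq C$. So $\fa(P+\grad w)\geq\fa(P)+w_z/2$ for small $\omega$, which gives (c). At full amplitude, $P_2'\geq P_2+M$ and \eqref{e.K} would give $\fa(P')>a_+$, contrary to (c).
\end{proof}

\subsection{Steep supports need many defects}

\begin{corollary}\label{c.cluster}
For each $n\geq1$ and $\eta>0$ there is $s_0$ with the following property. Let $s\geq s_0$, and let $\psi$ have a $(P,s,s^{-1/2})$-support at $X_0$ with $|P_1|\leq p_1/2$ and $\fa(P)\geq a_0+\eta$. Then $B_s(X_0)$ contains more than $n$ defect centers.
\end{corollary}

\begin{proof}
We may assume $\eta\leq\delta_0/8$ and, lowering $P_2$, that $\fa(P)=a_0+\eta$. Suppose there are at most $n$ centers, and let $\Sigma$ be the set of their abscissas. Fix $\omega$, and fix $\beta$ with $C\beta<\eta$ and $C_n\beta\leq\delta_0/4$. For large $s$, Proposition \ref{p.descent} applies at full amplitude with $r=s$ and $\sigma=1$. The point $X_1$ lies in no defect, so $a(X_1)=a_0$. This contradicts (c).
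\end{proof}

The next lemma gives the same conclusion for slopes which exceed $a_0$ only by about $1/r$.

\begin{lemma}\label{l.rough}
There is $\bar C$ such that the following holds for each $n\geq1$ and all $r\geq r(n)$, with $\beta=r^{-1}\log^2r$. If $\psi$ has a $(P,r,\beta)$-support at $X_0$ with $|P_1|\leq p_1/4$ and $\fa(P)\geq a_0+\bar C\beta$, then
\[W=\{|x-x_0|\leq r,\ |y-y_0-P_1(x-x_0)|\leq2\log^2r\}\]
contains more than $n$ defect centers.
\end{lemma}

\begin{proof}
Lower $P_2$ so that $\fa(P)=a_0+\bar C\beta$, and use flat coordinates with center $X_0$ and tilt $P_1$. Let $\chi$ be the function \eqref{e.test} with $w=0$, written in these coordinates. Then $\Delta\chi\geq c\beta/r$ and $|D^2\chi|\leq C\beta/r$. By \eqref{e.plane}, $\partial_2\chi\geq\beta$ if $\bar C$ is large, and $|\grad\chi|\leq C\beta$. So for large $r$, $\chi$ satisfies the hypotheses of Lemma \ref{l.super} with the sign $+$ and a fixed $c_0$.

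Suppose that $W$ contains at most $n$ centers $(x_i,y_i)$. Let $\sigma$ be a large constant, and put
\[K=\ep_0\sigma/n,\qquad w=\sum_iG^+_{K,(x_i-x_0,-\sigma)}.\]
Then $\osc w\leq C\sigma\log r\leq\beta r$ for large $r$. By Lemma \ref{l.super}, $\chi+w$ has $\cL>0$ and $\fa>a_0$. So the touching point of Lemma \ref{l.touch} is a wall point $X'$ inside a defect, whose center belongs to $W$. For this center $\varrho_i\leq2\sigma$. Hence Lemma \ref{l.super} gives $\fa\geq a_0+\eta$ at $X'$, where $\eta=c\ep_0/(4n)$ does not depend on $\sigma$.

Let $s=s_0(n,\eta)$. Since $|D^2(\chi+w)|\leq C/\sigma$, for large $\sigma$ the tangent plane at $X'$ is a support at scale $s$ as in Corollary \ref{c.cluster}. So $B_s(X')$ contains more than $n$ centers. But $B_s(X')\subset W$ for large $r$, a contradiction.
\end{proof}

\section{Pinned barriers on a single site}\label{s.single}

In this section $a=a_1$ and flat coordinates are centered at the origin. A barrier $A$ in $\HH$ has \emph{tail $k$} at tilt $p$ if, for some $C$,
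\begin{equation}\label{e.tail}
\{v\geq k\log(1+|\zeta|)+C\}\subset A\subset\{v\geq k\log(1+|\zeta|)-C\}.
\end{equation}
Let $k_*$ be the supremum of the tails at tilt $0$. The barrier $\{v\geq2\}$ shows that $k_*\geq0$. We say that $A$ \emph{meets the defect} if it meets $\overline{B_1}\times\{0\}$.

\begin{proposition}\label{p.single}
We have $k_*<\infty$. Moreover $k_*=k_{\adv}(e)$ in case \textup{(A)}, and $k_*=-k_{\rec}(e)$ in case \textup{(R)}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Holding)} Let $0<k<k_*$. There are $p_0>0$ and $C$ such that for every $|p|\leq p_0$ there is a barrier $A_p$ satisfying \eqref{e.tail}.
\item \textup{(Release)} Let $k>k_*$. There are $p_0>0$ and $R_0$ such that the following holds for $|p|\leq p_0$ and $R\geq R_0$. If $A$ is a barrier over $\{|\zeta|<2R\}$, $v_A$ is bounded below, and $v_A\geq k\log R$ on $\{|\zeta|=R\}$, then $A$ does not meet the defect.
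\item If $a_1\geq a_0$ and $a_1\not\equiv a_0$, then $k_*>0$.
\end{enumerate}
\end{proposition}

The difficulty is in (ii), where $A$ satisfies only a one-sided bound while \eqref{e.tail} is two-sided. We first show that a tail can be attached to any barrier which contains a solid column.

\begin{lemma}\label{l.glue}
Let $k>0$, $\sigma=\max\{2,k/\ep_0\}$, $h\geq\sigma$, $T\geq2$ and $R>h+\sigma$. Put $\varphi=T+G^-_{k,(0,h)}$. Let $A$ be a barrier with $v_A$ locally bounded below, such that
\[\{v\geq T,\ |\zeta-(0,h)|\leq\sigma\}\subset\inter A\quad\hbox{and}\quad v_A>\varphi\hbox{ on }\{|\zeta|=R\}.\]
Then $(A\cap\{|\zeta|\leq R\})\cup\{v\geq\varphi\}$ is a barrier with tail $k$.
\end{lemma}

\begin{proof}
Since $\varphi\geq T\geq2$, the set $\{v\geq\varphi\}$ misses the defect. By Lemma \ref{l.super} it is a barrier outside the core. Over the core it lies in $\inter A$, and over $\{|\zeta|=R\}$ its interior contains $A$.
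\end{proof}

\subsection{Thickening a capillary barrier}
In this subsection points of $\R^3$ are $(\xi,t)\in\R^2\times\R$, and $D_s=\{|\xi|<s\}$. The \emph{interior condition} is the condition in (C) at points off the wall. It is invariant under similarities.

\begin{lemma}\label{l.fill}
Given $\ep\in(0,\frac12)$ and $N_0\geq1$ there are $N\geq N_0+2$ and $\eta>0$ with the following property. Let $A$ be relatively closed in the cylinder $D_{3N}\times(-2,2)$ and satisfy the interior condition. Suppose that $\{t\geq1\}\subset A\subset\{t\geq0\}$ in the cylinder, and that $\dist(0,A)\leq\eta$. Then there is a relatively closed $A'\supset A$ satisfying the interior condition, with
\[D_{N_0}\times[\ep,1]\subset A'\subset A\cup(\overline{D_N}\times[0,1]).\]
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $u(\xi)=\min\{t:(\xi,t)\in A\}\in[0,1]$. We claim that, for fixed $N$, $\int_{D_N}u\to0$ as $\eta\to0$, uniformly in $A$.

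The function $u$ is a viscosity supersolution of the minimal surface equation. In $D_{2N}$ so is the $1$-Lipschitz function $w(\xi)=\inf_{\xi'}(u(\xi')+|\xi-\xi'|)$. Regularizing by quadratic inf-convolution shows that $w$ is also a weak supersolution. That is, $\dv(b\grad w)\leq0$ with $b=(1+|\grad w|^2)^{-1/2}\in[\frac12,1]$. Since $w\geq0$ and $w(0)\leq2\eta$, the weak Harnack inequality and the Lipschitz bound give $w\to0$ uniformly on $D_{N+1}$. Testing with $(\sup_{D_{N+1}}w-w)$ times the square of a cutoff gives $\grad w\to0$ in $L^2(D_N)$. Almost everywhere in $\{w<u\}$ we have $|\grad w|=1$, so the measure of this set in $D_N$ tends to zero. The claim follows.

{\bf Step 2.} Let $A_l$ be the union of the closed grid cubes of diameter $1/l$ which meet $A$. It contains $A$ in its interior. Let $E_l$ minimize the perimeter in $D_{2N}\times(-2,2)$ among sets with
\[A_l\subset E_l\subset A_l\cup\big(D_N\times(-2/l,1)\big).\]
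Put $V(s)=|(D_s\times(0,1))\setminus E_l|$. Comparison with $E_l\cup(D_s\times(-2/l,1))$ gives, for a.e. $s<N$,
\[\Per(E_l;D_s\times(-2,2))\leq\pi s^2+V'(s)+4\pi N/l .\]
Almost every vertical line crosses the reduced boundary of $E_l$ at least once. The slice of $E_l$ over $\xi$ contains an interval around $u(\xi)$. So the line crosses at least three times if this slice omits a subset of $(u(\xi),1)$ of positive length. The set of such $\xi\in D_s$ has measure at least $V(s)-\int_{D_N}u$. By slicing,
\[V'\geq2(V-\epsilon_l),\qquad\hbox{where }\ \epsilon_l=\int_{D_N}u+\frac{2\pi N}l .\]
Hence $V(N_0+1)\leq\epsilon_l+\pi N^2\exp(-2(N-N_0-1))$.

Enlarging $E_l$ inside $D_N\times(0,2)$ cannot lower its perimeter. The usual density estimate, which uses only such competitors \cite{Maggi}, gives $c>0$ such that, for balls $B_\ep$ in this region, $|B_\ep\setminus E_l|\leq c\ep^3$ implies $|B_{\ep/2}\setminus E_l|=0$. Choose $N$, then $\eta$, so that $V(N_0+1)\leq c\ep^3$ for large $l$. Then the support $\bar E_l$ of the Lebesgue measure on $E_l$ contains $D_{N_0}\times[\ep,1]$.

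{\bf Step 3.} Outside $A_l$ the set $\bar E_l$ satisfies the interior condition, as in \cite{CC}. Indeed, suppose that $\phi|_{\bar E_l}$ has a strict local minimum $0$ at a point outside $A_l$ where $\dv(\grad\phi/|\grad\phi|)<0$. By the divergence theorem, removing the small cap $E_l\cap\{\phi<\epsilon\}$ near this point would lower the perimeter.

Let $A'$ be a subsequential Hausdorff limit of the $\bar E_l$. It satisfies the stated inclusions. It satisfies the interior condition off $A$ by stability, and at points of $A$ because $A\subset A'$.
\end{proof}

\subsection{One-sided bounds determine the threshold}
For the Bernoulli cases we use the following results of Feldman and Kim. The single-site solutions defining $k_{\adv}$ and $k_{\rec}$ are those which are \emph{proper}, meaning that they blow down to $(X\cdot e)_+$ together with their positivity sets. Each satisfies $u=X\cdot e+k\log|X|+O(1)$ at infinity in $\overline{\{u>0\}}$, for some $k$ \cite[Theorem 4.1]{FKext}. Next, impose the data $(X\cdot e+k\log R)_+$ on $\partial B_R$.
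\begin{itemize}
\item Let $\kappa^R_{\adv}$ be the supremum of the $k$ for which the minimal supersolution above $(X\cdot e-1)_+$ vanishes somewhere in $\overline{B_1}$.
\item Let $\kappa^R_{\rec}$ be the infimum of the $k$ for which the support of the maximal subsolution below $(X\cdot e+1)_+$ meets $\overline{B_1}$.
\end{itemize}
Then $\kappa^R_{\adv}\to k_{\adv}$ and $\kappa^R_{\rec}\to k_{\rec}$ as $R\to\infty$ \cite[Theorem 4.4]{FK}.

\begin{lemma}\label{l.onesided}
Let $p=0$, $k>0$ and $C_0>0$. Suppose that over every half-disc $\{|\zeta|<R\}$ there is a barrier which meets the defect and lies in $\{v\geq k\log(1+|\zeta|)-C_0\}$. Then $k\leq k_*$. Moreover $k_*=k_{\adv}$ in case \textup{(A)}, and $k_*=-k_{\rec}$ in case \textup{(R)}.
\end{lemma}

\begin{proof}
Fix $0<k'<k$.

{\bf Cases (A) and (R).} Write $\hat k$ for $k_{\adv}$ or $-k_{\rec}$. Proper solutions give barriers satisfying \eqref{e.tail}, so $\hat k\leq k_*$.

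Let $A$ be the given barrier over $\{|\zeta|<10R\}$, with $R$ large. For small $\epsilon$ the function $v_A-G^+_{\epsilon,(0,-1)}$ has an interior minimum. By Lemma \ref{l.super} it is attained in the defect. Letting $\epsilon\to0$ gives $v_A\geq-1$. In the cylinder $\overline{B_R}\times[0,5R)$ the barrier $A\cup\{v\geq k'\log R\}$ comes from a function $u$. A point with $|X|=R$ and $-1\leq v\leq k'\log R$ has $|\zeta|\geq R/2$, so it is not in $A$.

In case (A), $u$ is therefore a supersolution above $(X\cdot e-1)_+$, with data $(X\cdot e+k'\log R)_+$, which vanishes somewhere in $\overline{B_1}$. So $\kappa^R_{\adv}\geq k'$. In case (R) we get $\kappa^R_{\rec}\leq-k'$ in the same way. Hence $k\leq\hat k$.

Finally, any barrier with tail $k>0$ meets the defect, as one sees by minimizing $v_A-G^+_{k/2,(0,-\sigma)}$ with $\sigma$ large. So it satisfies the hypothesis of the lemma, and $k_*\leq\hat k$.

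{\bf Case (C).} Taking a Hausdorff limit, we get a barrier $A$ in $\HH$ with the same two properties. We claim that for each $\eta\in(0,\frac12)$ and all large $h$,
\begin{equation}\label{e.low}
\min\{v_A(\zeta):|\zeta-(0,h)|\leq\eta h\}\leq\eta h .
\end{equation}
Suppose this fails along a sequence $h\to\infty$. For small $\eta'=\eta'(\eta)>0$ the function
\[\varphi_h=\eta'\big(h^2|\zeta-(0,h)|^{-1}-h\big)-C_0\]
has $\cL>0$ where $|\zeta-(0,h)|\geq\eta h$, by \eqref{e.lin}. It lies below $v_A$ where $|\zeta-(0,h)|=\eta h$ and where $|\zeta-(0,h)|\geq h$. So it lies below $v_A$ in between. In the limit $v_A\geq\eta'\zeta_2-C_0$ on $\Pi$. Since $v_A$ is finite at a wall point, this contradicts Corollary \ref{c.cluster} with $n=1$.

Fix $\ep\in(0,\frac12)$ with $k'+2\ep k<k$, and let $\sigma$ be as in Lemma \ref{l.glue} for $k'$. Take $N$ from Lemma \ref{l.fill} with $N_0=|a_0|+1$. For large $R$ put $T=k\log R$ and $h=N_1T$, and consider the barrier $A_1=A\cup\{v\geq T\}$. Apply the similarity which takes the planes $\{v=-C_0\}$ and $\{v=T\}$ to $\{t=0\}$ and $\{t=1\}$, and takes the point $\zeta=(0,h)$, $v=-C_0$ to the origin. We fix $N_1$ so large that the cylinder $D_{3N}\times(-2,2)$ misses the wall.

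By \eqref{e.low}, Lemma \ref{l.fill} applies to $A_1$ when $R$ is large. It produces a barrier $A_2\supset A_1$ which differs from $A_1$ only within distance $CT$ of the origin. The column $\{|\zeta-(0,h)|\leq\sigma,\ -C_0\leq v\leq T\}$ is mapped into $D_{N_0}\times[0,1]$. So
\[\{v\geq2\ep T,\ |\zeta-(0,h)|\leq\sigma\}\subset\inter A_2 .\]
On $\{|\zeta|=R\}$ we have $v_{A_2}\geq T-C_0>2\ep T+G^-_{k',(0,h)}$. Lemma \ref{l.glue} now gives a barrier with tail $k'$. Thus $k'\leq k_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.single}]
Take $\sigma$ and $K$ as in the proof of Lemma \ref{l.rough}, with $n=1$. If $A$ had tail $k>K$, then $v_A-G^+_{K,(0,-\sigma)}$ would attain its minimum. The argument of that lemma would then produce a second defect. So $k_*\leq K$. The identification of $k_*$ is in Lemma \ref{l.onesided}.

(i) Let $A$ have a tail larger than $k$ at tilt $0$, and take $h=\sigma$. Choose $T$ large and then $R$ large, so that the hypotheses of Lemma \ref{l.glue} hold with room to spare. They involve a bounded set of $\xi$, so they persist for all small tilts.

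(ii) Suppose there are counterexamples $A_l$ with $p_l\to0$ and $R_l\to\infty$. Let $\sigma=\max\{1,k/\ep_0\}$. By Lemma \ref{l.super}, the minimum of $v_{A_l}-G^+_{k,(0,-\sigma)}$ over $\{|\zeta|\leq R_l\}$ is attained on $\{|\zeta|=R_l\}$ or in the defect. In either case it is at least $-C(k)$. So $v_{A_l}\geq k\log(1+|\zeta|)-C$. On any fixed half-disc, for large $l$, the same bound holds at tilt $0$ with $C+1$. Lemma \ref{l.onesided} gives $k\leq k_*$, a contradiction.

(iii) Suppose $a_1(x_*,y_*)>a_0$. Let $\phi\geq0$ be smooth, of integral one, and supported close to $x_*$. With $\sigma=1$ put
\[G(\zeta)=\int\phi(t)\log|\zeta-(t,0)|\,dt-G^+_{1/2,(0,-1)}(\zeta).\]
Then $\Delta G=-\frac14\varrho^{-3}$, and $\partial_2G\leq\pi\phi-\frac14\varrho^{-2}$ on the wall. Also $|\grad G|\leq C\varrho^{-1}$ and $|D^2G|\leq C\varrho^{-2}$. By \eqref{e.lin} and Lemma \ref{l.basic}, $\{v\geq y_*+kG\}$ is a barrier for small $k>0$. Its tail is $k/2$.
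\end{proof}

\section{Pinned slopes in a Poisson medium}\label{s.poisson}

From now on $a$ is a medium built on $\cZ$, and
\[\lambda=\log(1/\rho),\qquad\mu=\rho\lambda .\]
All random events below depend on $\cZ$ only, so they serve for all such media.

\subsection{Outline of the proof of Theorems \ref{t.cap} and \ref{t.ber}}\label{s.outline}
Fix a direction $e_0$ and its coordinates. Small tilts $P_1$ parametrize a neighborhood of $e_0$. In the coordinates of the tilted direction, the set $\{y\geq P\cdot\xi\}$ becomes $\{y\geq\fa(P)z\}$. Propositions \ref{p.lower} and \ref{p.upper} show that, for $e$ in a neighborhood of $e_0$ which does not depend on $\rho$, the threshold $a_*(e)$ for the existence of a barrier satisfies
\begin{equation}\label{e.main}
\Big|\frac{a_*(e)-a_0}\mu-\frac\pi2mk_*(e_0)^2\Big|\leq\ep
\end{equation}
almost surely, for all small $\rho$. Comparing with the same estimate centered at $e$ gives $\frac\pi2m|k_*(e)^2-k_*(e_0)^2|\leq2\ep$. So $k_*$ is continuous, which with Proposition \ref{p.single} proves Theorem \ref{t.single}. A finite cover of $S^1$ then makes \eqref{e.main} uniform in the direction.

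The barriers of Proposition \ref{p.lower} come from functions on $\R^2$ in cases (A) and (R). So \eqref{e.main} holds for $a_*=-1/Q_{\adv}$ with $a_0=-1$, and for $a_*=1/Q_{\rec}$ with $a_0=1$. This is Theorem \ref{t.ber}. In case (C) we have $a_*=-\cot\theta_{\adv}$ and $d(-\cos\theta)=\sin^3\theta\,d(-\cot\theta)$. Since
\[\sin^3\theta_Y\cdot\frac\pi2mk_*^2=\frac{F_{\adv}^2}{2\pi\sin^2\theta_Y},\]
we obtain the advancing half of Theorem \ref{t.cap}. Exchanging the phases gives the other half.

The rest of this section provides the two tools which are common to both propositions: a reduction to typical windows, and test functions in such windows.

\subsection{Regular windows}
For a center $X_0$ and a tilt $p$, rescale the wall by
\[\hat x=\rho(x-x_0),\qquad\hat y=\lambda^{-1}\big(y-y_0-p(x-x_0)\big).\]
The rescaled centers $(\hat x_i,\hat y_i)$ form a Poisson process of intensity $\lambda$.

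\begin{definition}
Let $L\geq1$ and $0<\eta\leq1/(100L)$. The pair $(X_0,p)$ is \emph{$(L,\eta)$-regular} if the rescaled centers in $[-L,L]^2$ satisfy:
\begin{enumerate}[label=(R\arabic*)]
\item $\big|\lambda^{-1}\#\{i:(\hat x_i,\hat y_i)\in\mathcal C\}-|\mathcal C|\big|\leq\eta$ for every convex $\mathcal C\subset[-L,L]^2$;
\item $\sum_{j\neq i}\log_+(\eta^2/|\hat x_i-\hat x_j|)\leq\eta\lambda$ for every $i$.
\end{enumerate}
\end{definition}

The \emph{cell} of $(X_0,p)$ is the set of pairs $(X',p')$ with $|\hat x'|,|\hat y'|\leq1$ and $|p'-p|\leq\mu$.

\begin{lemma}\label{l.prob}
There is $\nu=\nu(L,\eta)\in(0,\frac14]$ such that the following holds for small $\rho$. For each $(X_0,p)$ there is an event of probability at least $1-\rho^{5\nu}$, depending only on the rescaled centers in $[-3L,3L]^2$, on which every pair in the cell is regular.
\end{lemma}

\begin{proof}
The window of a pair in the cell is an area preserving affine image of $[-L,L]^2$, contained in $[-3L,3L]^2$. So it suffices to have (R1) and (R2) in the larger square.

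Divide this square into a fine grid, depending on $L$ and $\eta$. By the Chernoff bound, with probability $1-C\rho^{c}$ every grid square holds nearly its expected number of points. The grid squares meeting the boundary of a convex set have small total area, uniformly in the set. This gives (R1).

For (R2) use the Mecke formula and the exponential moment of order $\frac12$. Since $\int((\eta^2/|t|)^{1/2}-1)_+\,dt=2\eta^2$, the expected number of indices violating (R2) is at most
\[36L^2\lambda\exp\big(-\tfrac12\eta\lambda+12L\eta^2\lambda\big)\leq36L^2\lambda\rho^{\eta/4}.\qedhere\]
\end{proof}

\subsection{From macroscopic supports to regular windows}

\begin{theorem}\label{t.renorm}
Fix $L$, $\eta$, $p_0\in(0,p_1/4]$, $\ep>0$ and $\alpha\in\R$. If $\rho$ is small, then almost surely the following holds for all large $R$ and all graph supersolutions $\psi$. Suppose that $\psi$ has a $(P,R^{1/2},R^{-1/2})$-support at a point of $B_R$, with
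\[|P_1|\leq p_0/2,\qquad\fa(P)\geq a_0+(\alpha+\ep)\mu .\]
Then $\psi$ has a $(P',L/\rho,\rho)$-support at a point $X'$, with
\begin{equation}\label{e.goal}
|P_1'|\leq p_0,\qquad\fa(P')\geq a_0+\alpha\mu,\qquad(X',P_1')\hbox{ is }(L,\eta)\hbox{-regular}.
\end{equation}
\end{theorem}

We use Proposition \ref{p.descent} with $\omega$ so small that $\omega(a_+-a_-+2\delta_0)\leq p_0/8$. This fixes $\gamma$. We first treat the last step of the descent. Irregular windows are too frequent to be removed at full amplitude. But by Lemma \ref{l.rough}, an amplitude slightly larger than $\mu$ is enough for them.

\begin{lemma}\label{l.last}
Let $N\geq1$ and let $\rho$ be small. For each $Y\in\Z^2$ there is an event $\mathcal G(Y)$ of probability at least $1-\rho^N$, depending only on $\cZ\cap B_{\rho^{-2}}(Y)$, on which the following holds. If $\psi$ has a $(P,\rho^{-2},\rho^2)$-support at $X_0\in B_1(Y)$, with $|P_1|\leq3p_0/4$ and $\fa(P)\geq a_0+(\alpha+\ep/2)\mu$, then the conclusion of Theorem \ref{t.renorm} holds.
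\end{lemma}

\begin{proof}
Put $\nu'=\gamma\nu/4$ and
\[r=\rho^{-1-\nu},\qquad\sigma=\rho^{-1-2\nu'},\qquad s=\rho^{-1+\nu'/2},\qquad M=\rho^{1-\nu'},\qquad\beta=\rho .\]
Let $n$ be a large integer, depending on $N$, $\nu$ and $\nu'$.

{\bf Step 1.} (The event) Fix $p\in\rho^2\Z$ with $|p|\leq p_0$. Consider the pairs $(X,p')$ with
\begin{equation}\label{e.pairs}
|x-Y_1|\leq r,\qquad|y-Y_2-p(x-Y_1)|\leq2\rho^{-\nu},\qquad|p'-p|\leq3M .
\end{equation}
Cover the range of $x$ by $C\rho^{-\nu}$ intervals of length $1/\rho$. The pairs with $x$ in a given interval are covered by $C\rho^{-2\nu}$ cells centered over that interval. Call the interval \emph{bad} if the event of Lemma \ref{l.prob} fails for one of these cells. This has probability at most $C\rho^{3\nu}$.

Intervals more than $8L/\rho$ apart are bad independently. So the probability that there are $n+1$ bad intervals with this separation is at most $(C\rho^{2\nu})^{n+1}$. If there are not, then all bad intervals lie within distance $10L/\rho\leq\sigma$ of a set $\Sigma_p$ with at most $n$ points.

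Next consider the parallelograms $W$ of Lemma \ref{l.rough} at scale $s$, with center in $B_r(Y)$ and slope in $[-1,1]$. Each lies in one of $C\rho^{-4}$ fixed parallelograms of area $Cs\lambda^2$. The probability that one of these contains more than $n$ points of $\cZ$ is at most $C\rho^{-4}(C\rho^{\nu'/2}\lambda^2)^{n+1}$.

Let $\mathcal G(Y)$ be the event that $\Sigma_p$ exists for every $p$ and that none of the fixed parallelograms contains more than $n$ points. For large $n$ it has the stated probability.

{\bf Step 2.} (The descent) Lower $P_2$ so that $\fa(P)=a_0+(\alpha+\ep/2)\mu$, and pick $p$ with $|p-P_1|\leq\rho^2$. The given support is also a $(P,r,\beta)$-support. Since $M(\sigma/r)^\gamma\leq\rho^{1+\nu'}$, Proposition \ref{p.descent} applies with $\Sigma=\Sigma_p$. The resulting pair $(X_1,P_1')$ satisfies \eqref{e.pairs}. Also $|P_1'|\leq p_0$, and $\fa(P')\geq a_0+\alpha\mu$ because $\rho=o(\mu)$. By (d), $\psi$ has a $(P',t,\rho)$-support at $X_1$ for every $t\leq L/\rho$.

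Suppose that $\dist(x_1,\Sigma_p)\leq\sigma$. By (c) and (e),
\[\fa(P')\geq a_0+M/4\geq a_0+\bar Cs^{-1}\log^2s .\]
Since $\rho\leq s^{-1}\log^2s$, Lemma \ref{l.rough} at scale $s$ contradicts $\mathcal G(Y)$. So $x_1$ lies in no bad interval, and $(X_1,P_1')$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.renorm}]
Let $r_0=\rho^{-2/\gamma}$ and $r_{l+1}=r_l^{12}$. Call $Y\in\Z^2$ \emph{$0$-bad} if $\mathcal G(Y)$ fails, where $N=100/\gamma$. Call $Y$ \emph{$(l+1)$-bad} if $B_{r_{l+1}}(Y)$ contains $24$ lattice points which are $l$-bad and more than $4r_l$ apart.

By induction, being $l$-bad depends only on $\cZ\cap B_{2r_l}(Y)$ and has probability at most $r_l^{-50}$. Indeed, by independence the next probability is at most
\[(Cr_{l+1}^2r_l^{-50})^{24}\leq r_l^{-600}=r_{l+1}^{-50}.\]
By the Borel--Cantelli lemma, almost surely $B_{2r_{l+1}^2}$ contains no $l$-bad point for all large $l$. Call $X\in\R^2$ \emph{$l$-good} if a nearest lattice point is not $l$-bad.

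Given a large $R$, choose $l_*$ with $r_{l_*}^2\leq R<r_{l_*+1}^2$. Lower $P_2$ so that $\fa(P)=a_0+(\alpha+\ep)\mu$. For $l=l_*,\dots,0$ we construct a $(P^l,r_l,1/r_l)$-support at an $l$-good point $X^l$, with
\begin{equation}\label{e.induct}
|P^l_1|\leq3p_0/4,\qquad a_0+(\alpha+\ep/2)\mu\leq\fa(P^l)\leq a_++\delta_0/8 .
\end{equation}
For $l=l_*$ we use the given support.

Suppose we have the support at level $l+1$. Since $X^{l+1}$ is $(l+1)$-good, the $l$-bad points in $B_{r_{l+1}-1}(X^{l+1})$ lie within $4r_l$ of at most $23$ points. Let $\Sigma$ be the set of their abscissas. Apply Proposition \ref{p.descent} at full amplitude with
\[r=r_{l+1},\qquad\sigma=r_l^3,\qquad\beta=\beta_l:=r_{l+1}^{-\gamma/2}.\]
This is allowed, since $\beta r\geq1$, since $M\geq\delta_0/4$ by \eqref{e.induct} and \eqref{e.K}, and since $(\sigma/r)^\gamma=r^{-3\gamma/4}$. The new point $X^l$ has abscissa farther than $\sigma$ from $\Sigma$, so it is $l$-good. By (d) it carries a $(P^l,r_l,1/r_l)$-support.

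We have $\sum_l\beta_l\leq\rho$. Summing (b) over the steps taken so far, the terms $P_2'-P_2$ telescope, and we get $|P_1^l-P_1|\leq p_0/8+C\rho$. From (c) we get $\fa(P)-C\rho\leq\fa(P^l)\leq a_+$. So \eqref{e.induct} persists. At level $0$ we conclude by Lemma \ref{l.last}.
\end{proof}

\subsection{Test functions in a regular window}\label{s.window}
Let $(X_0,p)$ be $(L,\eta)$-regular. Use its flat coordinates, and put $\hat\zeta=\rho\zeta$. The center $Z_i$ has $\zeta=\zeta^i:=(\hat x_i/\rho,0)$ and $v=\lambda\hat y_i$.

The data of the construction are a number $H\geq1$, a polynomial $\bar\varphi(\hat\zeta)$ of degree two, and a compactly supported piecewise linear function $\kappa$, which may have jumps. We think of $\bar\varphi$ as the mean position of the interface, and of $\kappa(d)$ as the load on a defect at depth $d$ behind it. We always take $L$ large in terms of these data. Let $\cI$ be the set of $i$ with $|\hat x_i|\leq2H$ and $|\hat y_i|\leq L$. Put
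\[d_i=\bar\varphi(\hat x_i,0)-\hat y_i,\qquad k_i=\kappa(d_i),\qquad\bar\kappa=\int_\R\kappa,\qquad U(\hat\zeta)=\bar\kappa\int_{-2H}^{2H}\log|\hat\zeta-(t,0)|\,dt .\]
With $\sigma=\lambda^2$ define
\begin{equation}\label{e.phi}
\varphi^\pm(\zeta)=\lambda(\bar\varphi-U)(\rho\zeta)+\sum_{i\in\cI}\big(G^\pm_{k_i,c_i}(\zeta)-k_i\lambda\big).
\end{equation}
Here $c_i=\zeta^i+(0,\sigma)$ if $\pm k_i<0$, and $c_i=\zeta^i-(0,\sigma)$ otherwise.

We write $\err$ for any quantity bounded by $C\eta\log(1/\eta)+o(1)$ as $\rho\to0$. The constant $C$ depends only on $L$ and on bounds for the data, and the bound is uniform over regular windows.

\begin{lemma}\label{l.window}
For small $\rho$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The points $\zeta^i$, $i\in\cI$, are at least $\rho^{-3/4}$ apart.
\item For each $\hat\zeta\in\Box_H$ there are $i\in\cI$ and $t\in[0,1]$ with $\varphi^\pm/\lambda=\bar\varphi(\hat\zeta)-tk_i+\err$. Moreover, for $\hat\zeta\in\Box_H$ and $i\in\cI$,
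\begin{align}
\varphi^\pm/\lambda&=\hat y_i+d_i-k_i+\err&&\hbox{if }|\zeta-\zeta^i|\leq2\sigma,\label{e.tip}\\
\varphi^\pm/\lambda&=\hat y_i+d_i-\tfrac12k_i+\err&&\hbox{if }|\zeta-\zeta^i|=\rho^{-1/2}.\label{e.ring}
\end{align}
\item Suppose that $\pm\Delta\bar\varphi>0$, and that $\pm(\partial_2\bar\varphi-\pi\bar\kappa)>0$ on the wall. Then for $\hat\zeta\in\Box_H$, outside the cores, the graph of $\varphi^\pm$ has small gradient, $\pm\cL>0$, and $\pm(\fa-a_0)>0$ on the wall.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R2), $|\hat x_i-\hat x_j|\geq\eta^2\rho^\eta$, which gives (i). By (R1), $\#\cI\leq C\lambda$.

For (ii), choose $i$ with $\hat x_i$ closest to $\hat\zeta_1$. The $i$-th term of the sum in \eqref{e.phi} is $-tk_i\lambda+O(1)$, with $t=\lambda^{-1}\log_+(1/(\rho\varrho_i))\in[0,1]$. For $j\neq i$ we have $|\hat\zeta-(\hat x_j,0)|\geq\frac12|\hat x_i-\hat x_j|$. By (i), the $j$-th term is therefore $k_j\log|\hat\zeta-(\hat x_j,0)|+o(1)$. Replace the distance here by its maximum with $\eta^2/2$. By (R2) this changes the sum by at most $C\eta\lambda$. So $\lambda^{-1}$ times the sum over $j\neq i$ equals $\lambda^{-1}\sum_{j\in\cI}h(\hat x_j,\hat y_j)+\err$, where
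\[h(\hat x,\hat y)=\mathbf 1_{|\hat x|\leq2H}\ \kappa\big(\bar\varphi(\hat x,0)-\hat y\big)\,\log\max\{|\hat\zeta-(\hat x,0)|,\eta^2/2\}.\]

The function $\kappa$ has bounded variation, and the last factor has variation at most $C\log(1/\eta)$ in $\hat x$. So $h$ is a superposition, of total mass $C\log(1/\eta)$, of indicators of sets cut out of $[-L,L]^2$ by a vertical strip and one side of a parabola. Each such set is convex or a difference of two convex sets. By (R1),
\[\lambda^{-1}\sum_{j\in\cI}h(\hat x_j,\hat y_j)=\int h+\err=U(\hat\zeta)+\err .\]
This proves the first claim. In the situations of \eqref{e.tip} and \eqref{e.ring} the closest index is $i$, by (i). There $\bar\varphi(\hat\zeta)=\hat y_i+d_i+o(1)$, and $t=1+o(1)$ or $t=\frac12+o(1)$ respectively.

For (iii), note that $U$ is harmonic and smooth on $\Box_H$ up to the wall, where $\partial_2U=\pi\bar\kappa$. Thus $\chi=\lambda(\bar\varphi-U)(\rho\,\cdot)$ satisfies
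\[|\grad\chi|\leq C\mu,\qquad|D^2\chi|\leq C\rho\mu,\qquad\pm\Delta\chi\geq c\rho\mu,\qquad\pm\partial_2\chi\geq c\mu\hbox{ on the wall}.\]
Also $\sum|k_i|\leq C\lambda=o(\sigma)$. So Lemma \ref{l.super} applies.
\end{proof}

In the next two sections $\ep\in(0,\frac1{10})$ is given, and the parameters are chosen in the following order. First
\begin{equation}\label{e.H}
H=\Lambda(k_*+4)/(2\ep),\qquad\bar g(\hat\zeta)=\frac{\ep H}{2\Lambda}\,g(\hat\zeta/H).
\end{equation}
Then $\Delta\bar g>0$, $\partial_2\bar g=-\ep$ on the wall, $\bar g\leq0$ on $\Box_H$, and $\bar g\leq-k_*-4$ on $\Box_H\setminus\Box_{H/2}$. Next we take $L$ so large that $\{\hat\zeta\in\Box_H\}\subset\Box_{L/\rho}(x_0)$, and that all the surfaces constructed below stay in $\{|v|\leq(L-1)\lambda\}$. Then these surfaces can only meet defects with index in $\cI$, and the defects they meet are isolated. Finally we take $\eta$, and then $\rho$, so small that every $\err$ is less than $\ep/10$ in absolute value.

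\section{Asymptotic lower bound}\label{s.lower}

\begin{proposition}\label{p.lower}
For every $\ep>0$ there are $p_*,\rho_0>0$ such that the following holds almost surely if $\rho<\rho_0$. For every $P\in\cK$ with $|P_1|\leq p_*$ and $\fa(P)\leq a_0+(\frac\pi2mk_*^2-\ep)\mu$, there are a barrier $A$ in $\HH$ and a constant $C$ with
\[\{y\geq P\cdot\xi+C(1+|\xi|)^{2/3}\}\subset A\subset\{y\geq P\cdot\xi\}.\]
\end{proposition}

We will use Perron's method, through the following property of its envelopes.

\begin{definition}
An upper semicontinuous function $\Psi:\Omega_0\to\R$, with $\Omega_0\subset\Pi$ open, is \emph{minimal} if the following holds for every compact $\Omega\subset\Omega_0$. Let $B$ be a closed set over $\Omega$ which is bounded below in $y$, is a barrier over $\inter\Omega$, and lies in $\{y>\Psi\}$ over $\partial\Omega$. Then $\inter B$ misses the graph of $\Psi$.
\end{definition}

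If $\Psi$ is minimal, then $-\Psi$ is a graph supersolution for the reflected coefficient $-a(x,-y)$, with $-\cK$ in place of $\cK$. Indeed, suppose that $\varphi$ touches $\Psi$ strictly from above, with $\grad\varphi\in\cK$ and $\cL\varphi<0$ at the touching point. If the point is on the wall, suppose also that $\fa(\grad\varphi)<a$ there. Then $B=\{y\geq\varphi-\epsilon\}$, over a small neighborhood and with $\epsilon$ small, contradicts minimality by Lemma \ref{l.basic}(ii).

\subsection{A barrier in a regular window}
Put
\[k^-=(k_*-5\ep)_+,\qquad\kappa(d)=(d-\ep)\mathbf 1_{[-\ep,\,k^-+\ep]}(d),\qquad f=\pi\bar\kappa-2\ep=\frac\pi2k_*^2+O(\ep).\]
The useful feature of this load is that $|d-\kappa(d)|\geq\ep$ for every $d$.

\begin{lemma}\label{l.seedlower}
There are $L,\eta,p_0$ such that the following is impossible for small $\rho$: $\Psi$ is minimal, $-\Psi$ has a $(-P,L/\rho,\rho)$-support at $(x_0,-y_0)$, the pair $(X_0,P_1)$ is $(L,\eta)$-regular, $|P_1|\leq p_0$, and $\fa(P)\leq a_0+m(f-\ep)\mu$.
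\end{lemma}

\begin{proof}
If $k^->0$, let $A_p$ be the barriers of Proposition \ref{p.single}(i) with $k=k^-+4\ep<k_*$. Take $p_0$ so small that these exist and that $p_0^2|f-\ep|\leq\ep$. We work in flat coordinates with $p=P_1$. By \eqref{e.plane}, the graph of $\Psi$ passes through the origin and lies in
\begin{equation}\label{e.below}
\{v/\lambda\leq f\hat\zeta_2+L/\lambda\}\qquad\hbox{for }\hat\zeta\in\Box_H .
\end{equation}

Let $\varphi^-$ be given by \eqref{e.phi} with $\bar\varphi=f\hat\zeta_2-\bar g-1$. Then $\Delta\bar\varphi<0$, and $\partial_2\bar\varphi=\pi\bar\kappa-\ep$ on the wall. Put $R=\rho^{-1/2}$. Over $\Omega=\{\hat\zeta\in\Box_{3H/4}\}$ define
\[B=\{v\geq\varphi^-\}\cup\bigcup_{i:\,k_i>0}B^i,\qquad B^i=(A_p+Z_i)\cap\{|\zeta-\zeta^i|\leq R\}.\]
We check that $B$ is a barrier over $\inter\Omega$. By \eqref{e.tip} and $|d_i-k_i|\geq\ep$, the contact line of $\varphi^-$ meets no defect. So by Lemma \ref{l.window}(iii), $\{v\geq\varphi^-\}$ is a barrier outside the cores. There is one core for each $i$ with $k_i>0$. For such $i$ we have $d_i-k_i=\ep$, and over the core
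\[\varphi^--\lambda\hat y_i\geq\ep\lambda/2>k\log(1+2\sigma)+C .\]
By \eqref{e.tail}, this part of $\{v\geq\varphi^-\}$ is interior to $B^i$.

The set $B^i$ is a barrier over $\{|\zeta-\zeta^i|<R\}$, since by Lemma \ref{l.window}(i) its boundary meets no other defect. On $\{|\zeta-\zeta^i|=R\}$, \eqref{e.ring} and $\log R=\lambda/2$ give
\[\varphi^--\lambda\hat y_i\leq\lambda\big(\ep+\tfrac12k^-+\tfrac1{10}\ep\big)=k\log R-\tfrac9{10}\ep\lambda .\]
So there $B^i$ is interior to $\{v\geq\varphi^-\}$. Hence $B$ is a barrier.

By Lemma \ref{l.window}(ii) and \eqref{e.tail}, $B\subset\{v/\lambda\geq\bar\varphi-k_*-1\}$. On $\partial\Omega$ we have $\bar\varphi\geq f\hat\zeta_2+k_*+3$. By \eqref{e.below}, $B$ lies strictly above $\Psi$ over $\partial\Omega$. But $\varphi^-(0)/\lambda\leq-1+2\ep+\err<0$, so the origin is interior to $B$. This contradicts minimality.
\end{proof}

\subsection{The global barrier}

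\begin{proof}[Proof of Proposition \ref{p.lower}]
Take $L,\eta,p_0$ from Lemma \ref{l.seedlower}. Apply Theorem \ref{t.renorm} to the reflected medium, with $\alpha=-m(f-\ep)$. Reflection preserves the law of $\cZ$ and the notion of regularity. So almost surely, for all large $R$:
\begin{itemize}
\item[($*$)] if $\Psi$ is minimal, then $-\Psi$ has no $(-P',R^{1/2},R^{-1/2})$-support at a point of $B_R$ with $|P_1'|\leq p_0/2$ and $\fa(P')\leq a_0+(m(f-\ep)-\ep)\mu$.
\end{itemize}
Since $\ep$ is arbitrary, it suffices to treat $P\in\cK$ with $|P_1|\leq p_0/4$ and $\fa(P)\leq a_0+(m(f-\ep)-2\ep)\mu$.

{\bf Step 1.} (A barrier away from one line) Let $\mathsf T$ be a linear bijection of $\Pi$ which turns $\mathbf A(P):D^2$ into a multiple of the Laplacian. Let $\Theta(\zeta)=|\zeta|^{2/3}\cos(\frac34\vartheta)$, where $\vartheta\in[-\frac\pi2,\frac\pi2]$ is the angle between $\zeta$ and $(0,1)$. This function is comparable to $|\zeta|^{2/3}$, and $\Delta\Theta\leq-c|\zeta|^{-4/3}$. For large $T$ put
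\[\varphi_0(\xi)=P\cdot\xi+\Theta\big(\mathsf T\xi+(0,T)\big),\qquad S=\{y\geq\varphi_0\}.\]
Then $|\grad\varphi_0-P|\leq CT^{-1/3}$ and $\cL\varphi_0<0$. So $S$ is a barrier in $\HH\setminus\Gamma$, where $\Gamma$ is its contact line. We will enlarge $S$ until $\Gamma$ is in its interior.

{\bf Step 2.} (Covering one point) Fix $(X_0,0)\in\Gamma$. Put $R=2(T+|x_0|)$ and $r=R^{1/2}$. Then $X_0\in B_R$, and ($*$) applies if $T$ is large. Let $\cF$ be the family of closed sets $A\supset S$ which are barriers in $\HH\setminus\Gamma$, and for which $A\setminus S$ is bounded and lies over $\Box_{2r}(x_0)$. This family contains $S$ and is closed under finite unions.

We claim that
\begin{equation}\label{e.apriori}
\psi_A\geq\varphi_0-Cr\qquad\hbox{for every }A\in\cF .
\end{equation}
Indeed, on $\Box_{3r}(x_0)$ the function $\varphi=(a_++\delta_0/2)z+\delta_0z^2/(24r)$ has gradient in $\cK$, $\cL\varphi>0$ and $\fa>a_+$. So the minimum of $\psi_A-\varphi$ over this box is not attained at a point where $\psi_A<\varphi_0$. Hence it equals the minimum of $\varphi_0-\varphi$, which gives \eqref{e.apriori}.

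Let $V=\bigcup_{A\in\cF}\inter A$ and $\Psi(x,z)=\max\{y:(x,y,z)\notin V\}$. Then $\Psi$ is upper semicontinuous, and $\varphi_0-Cr\leq\Psi\leq\varphi_0$. It is minimal in $\inter\Box_{2r}(x_0)$. To see this, let $B$ and $\Omega$ be as in the definition. The part of $B\setminus\inter S$ over $\partial\Omega$ is a compact subset of $V$, so it is interior to a single $A\in\cF$. Then $A\cup B\in\cF$, and so $\inter B\subset V$.

Suppose that $(X_0,0)\notin V$. Then $\varphi_0$ touches $\Psi$ from above at $(x_0,0)$. On $\Box_r(x_0)$ we have $|D^2\varphi_0|\leq CR^{-4/3}$. So $-\Psi$ has a $(-\grad\varphi_0(x_0,0),r,1/r)$-support at $(x_0,-y_0)$. For large $T$ this contradicts ($*$). Therefore $(X_0,0)$ is interior to some $A_{x_0}\in\cF$.

{\bf Step 3.} (Conclusion) Cover each piece $\Gamma\cap\{n\leq x\leq n+1\}$ by the interiors of finitely many $A_{x_0}$, with $x_0\in[n,n+1]$. Let $A$ be the union of all these sets. The sets $A_{x_0}\setminus S$ form a locally finite family. So $A$ is closed, it is a barrier off $\Gamma$, and it contains $\Gamma$ in its interior. Thus it is a barrier in $\HH$. Finally $A\supset S$, and $A\subset\{y\geq P\cdot\xi\}$ by \eqref{e.apriori}, because $\varphi_0-P\cdot\xi\geq cR^{2/3}\geq Cr$ on $\Box_{2r}(x_0)$.
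\end{proof}

\section{Asymptotic upper bound}\label{s.upper}

\begin{proposition}\label{p.upper}
For every $\ep>0$ there are $p_*,\rho_0>0$ such that the following holds almost surely if $\rho<\rho_0$. Let $|P_1|\leq p_*$ and $\fa(P)\geq a_0+(\frac\pi2mk_*^2+\ep)\mu$. Then there is no nonempty barrier $A$ in $\HH$ on which $y\geq P\cdot\xi-o(|X|+z)$ at infinity.
\end{proposition}

\subsection{Sweeping through a regular window}
Put $k^+=k_*+\ep$. Let $\kappa$ be the continuous piecewise linear function which vanishes outside $[-\ep,k^++3\ep]$, equals $d+\ep$ on $[-\ep,k^+]$, equals $k^++\ep$ on $[k^+,k^++2\ep]$, and is linear on $[k^++2\ep,k^++3\ep]$. Then
\begin{equation}\label{e.cross}
|d-\kappa(d)|<\ep\quad\hbox{implies}\quad\kappa(d)=k^++\ep .
\end{equation}
So a test surface with this load crosses a defect only while it pulls harder than the defect can resist. Put $f=\pi\bar\kappa+2\ep=\frac\pi2k_*^2+O(\ep)$.

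\begin{lemma}\label{l.seedupper}
There are $L,\eta,p_0$ such that the following is impossible for small $\rho$: $A$ is a barrier, $\psi_A$ has a $(P,L/\rho,\rho)$-support at $X_0$, the pair $(X_0,P_1)$ is $(L,\eta)$-regular, $|P_1|\leq p_0$, and $\fa(P)\geq a_0+mf\mu$.
\end{lemma}

\begin{proof}
Take $p_0\leq p_1/4$ from Proposition \ref{p.single}(ii) with $k=k^+$. By \eqref{e.plane}, in flat coordinates with $p=P_1$,
\[v_A(0)=0,\qquad v_A/\lambda\geq f\hat\zeta_2-L/\lambda\quad\hbox{for }\hat\zeta\in\Box_H .\]
For $s\in[-1,k_*+2]$ let $\varphi_s$ be the function $\varphi^+$ of \eqref{e.phi} with $\bar\varphi=\bar\varphi_s:=f\hat\zeta_2+\bar g+s$. Since $\kappa$ is continuous and nonnegative, $\varphi_s$ is smooth and depends continuously on $s$. We have $\Delta\bar\varphi_s>0$, and $\partial_2\bar\varphi_s=\pi\bar\kappa+\ep$ on the wall. By Lemma \ref{l.window}(ii),
\[\bar\varphi_s-k_*-3\ep\leq\varphi_s/\lambda\leq\bar\varphi_s+\ep .\]
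It follows that $\varphi_{-1}<v_A$ for $\hat\zeta\in\Box_H$, and that $\varphi_{k_*+2}(0)>v_A(0)$. By \eqref{e.H}, for every $s$ we have $\varphi_s<v_A$ when $\hat\zeta\in\Box_H\setminus\Box_{H/2}$.

So some $\varphi_s$ touches $v_A$ from below at a point with $\hat\zeta\in\Box_{H/2}$, and lies below $v_A$ on the whole box. By Lemma \ref{l.window}(iii), this point is on the wall and inside a defect, with center $Z_i$. By \eqref{e.tip}, $|d_i-k_i|<\ep/10$. By \eqref{e.cross}, $k_i=k^++\ep$. With $R=\rho^{-1/2}$, \eqref{e.ring} then gives
\[v_A-\lambda\hat y_i\geq\lambda\big(\tfrac12k_i-\tfrac15\ep\big)\geq k^+\log R\qquad\hbox{on }\{|\zeta-\zeta^i|=R\}.\]

Consider $A'=A\cup\{v\geq\lambda\hat y_i+k^+\log R\}$ over $\{|\zeta-\zeta^i|<2R\}$. Its boundary lies in $\{|v|\leq(L-1)\lambda\}$. By Lemma \ref{l.window}(i), the only defect in this region is the one at $Z_i$. So $A'-Z_i$ is a single-site barrier which satisfies the hypotheses of Proposition \ref{p.single}(ii). But it meets the defect, a contradiction.
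\end{proof}

\subsection{Proof of Proposition \ref{p.upper}}
Take $L,\eta,p_0$ from Lemma \ref{l.seedupper}, and work on the event of Theorem \ref{t.renorm} with $\alpha=mf$. Since $\ep$ is arbitrary and $P_2$ may be lowered, it suffices to treat $|P_1|\leq p_0/4$ and $\fa(P)=a_0+(mf+2\ep)\mu$.

Suppose that a barrier $A$ as in the statement exists. Then $\psi_A$ is a graph supersolution on $\Pi$, it is finite at some point $\xi_*$, and $\psi_A(\xi)\geq P\cdot\xi-o(|\xi|)$. Fix $\beta>0$ much smaller than $\ep\mu$. For large $R$ consider
\[\psi_A(\xi)-P\cdot\xi-\beta R\,g(\xi/R)\qquad\hbox{on }\Box_R .\]
This function is bounded at $\xi_*$ as $R\to\infty$, and it is at least $3\beta R$ outside $\Box_{R/2}$. So its minimum is attained in $\Box_{R/2}$. The test function has $\cL>0$, so the minimum is attained on the wall. The corresponding point $X_1$ has $|y_1-P_1x_1|\leq\beta R$, so $X_1\in B_R$.

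The gradient $P'$ of the test function at this point is within $C\beta$ of $P$, and the Hessian is at most $C\beta/R$. So $\psi_A$ has a $(P',R^{1/2},R^{-1/2})$-support at $X_1$, with $|P_1'|\leq p_0/2$ and $\fa(P')\geq a_0+(mf+\ep)\mu$. Theorem \ref{t.renorm} turns it into a support satisfying \eqref{e.goal}. This contradicts Lemma \ref{l.seedupper}. \qed

\end{document}
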